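\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\BA}{\mathbb A}
\newcommand{\CS}{\mathcal S}
\newcommand{\Cert}{\mathrm{CERTAINTY}}
\newcommand{\AC}{\mathbf{AC}^0}
\newcommand{\fn}[1]{\mathsf{#1}}
\newcommand{\prev}{\fn{prev}}
\newcommand{\zero}{\fn{zero}}
\newcommand{\one}{\fn{one}}

\begin{document}

\title[First-order consistent query answering]{First-Order Consistent Query
Answering Has No Effective Characterisation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that it is undecidable whether the certain answer to a Boolean
conjunctive query under primary keys is first-order definable. This holds for
constant-free queries over five binary relations, and there is no computable
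bound on the length of a definition when one exists. The proof characterises
first-order definability, for a suitable family of queries, by the size of
their critical obstructions. As a second application of the construction, we
describe a query whose certain answer problem is neither first-order definable
nor {\bf L}-hard. All the results are unconditional.
\end{abstract}

\maketitle

\section{Introduction}

A database that violates its primary keys can be repaired by keeping one fact
from each group of facts with the same key. For a Boolean conjunctive query
$q$, the problem $\Cert(q)$ asks whether $q$ is true in every repair of a given
database \cite{ABC}. This problem lies in {\bf coNP}, and is complete for that
class for some queries. For others it is defined by a first-order sentence,
called a \emph{rewriting} of $q$, so that an ordinary database system can solve
it without examining any repair. The question of which queries have a rewriting
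goes back to Fuxman and Miller \cite{FM}.

For queries in which no relation occurs twice the answer is known. Extending
work of Wijsen \cite{W12}, Koutris and Wijsen \cite{KW} gave an algorithm that
decides whether such a query has a rewriting, and showed that $\Cert(q)$ is
{\bf L}-hard when it has none. Queries with repeated relations, or
\emph{self-joins}, have been classified only in special cases (see the survey
\cite{W19}). These include queries over a single binary relation \cite{AKV},
path queries \cite{KOW1} and rooted tree queries \cite{KOW2}. For the last two
classes, rewritability is again decidable and its failure implies
{\bf L}-hardness. For self-join-free queries and for path queries,
rewritability is also equivalent to the boundedness of a fixpoint algorithm
\cite{FPSS}. Whether rewritability is decidable for all conjunctive queries has
remained open.

For constraint satisfaction problems the corresponding question was settled by
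Larose, Loten and Tardif \cite{LLT}. Starting from a theorem of Atserias
\cite{Ats}, they showed that such a problem is first-order definable exactly
when its critical obstructions have bounded diameter. They reduced this to the
existence of a link between two homomorphisms, which can be tested by removing
dominated elements. The test is finite because a link has only finitely many
possible cross-sections. Larose and Tesson \cite{LT} proved that all the
remaining constraint satisfaction problems are {\bf L}-hard.

In this paper we adapt the bounded-obstruction criterion of \cite{LLT} to repairs, and reach the
opposite conclusions. We construct queries for which the removal of dominated
blocks leaves only chains of implications (Proposition~\ref{paths}). For a
large family of these queries, a rewriting exists exactly when the chains have
bounded length (Theorem~\ref{equiv}). Keys, however, allow the cross-section of
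a chain to point to an unbounded data structure. We deduce that rewritability
is undecidable (Theorem~\ref{undec}), and that the length of rewritings has no
computable bound (Corollary~\ref{nobound}). By forcing every long chain to carry
its own shortcuts, we also obtain a problem that is neither first-order
definable nor {\bf L}-hard (Theorem~\ref{gap}).

Several ingredients come from elsewhere. The simulation of a consistent relation
by two parallel atoms appears in \cite{KW}. Our undecidable problem is Hooper's
\cite{Hoo}, which was applied to the boundedness of Datalog programs in
\cite{HKMV}; Datalog with functional dependencies was considered in \cite{AH}.
The shortcuts of Section~\ref{secgap} are those of Fenwick \cite{Fen}, and they
are maintained by a counter in the spirit of \cite{BER}.

A small example shows the mechanism. Consider the query
$V(x,1)\wedge P(y,x)\wedge V(y,0)$, where $0$ and $1$ are constants and first
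positions are keys. Take the facts $P(y_i,y_{i-1})$ for $1\le i\le n$, the facts
$V(y_i,0)$ and $V(y_i,1)$ for $0<i<n$, and the facts $V(y_0,1)$ and $V(y_n,0)$.
A repair gives each $y_i$ a value, and must pass from $1$ to $0$ somewhere. So
the query is certain, and this ceases to be true if any one block is deleted.
We shall add atoms requiring $y$ to describe the configuration of a machine one
step after $x$. The main difficulty is that a step is a choice among several
transitions, whereas a conjunctive query has no disjunction.

\section{Preliminaries}

\subsection{Repairs and critical obstructions}

All our relations are binary, with the first position as key. A \emph{database}
is a finite set of facts $R(a,b)$. A \emph{block} is the set of all its facts
with a given relation $R$ and a given key $a$, provided that this set is not
empty. A \emph{repair} consists of one fact from each block. A \emph{query} is
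an existentially quantified conjunction of atoms, without constants or free
variables.

A database is an \emph{obstruction} for $q$ if all its repairs satisfy $q$.
Thus $\Cert(q)$ is the class of obstructions for $q$. It is \emph{first-order
definable} if it is defined by a first-order sentence using only the database
relations and equality. An obstruction is \emph{critical} if no proper subset of
its blocks forms an obstruction.

\begin{lemma}\label{finite}
If $q$ has finitely many critical obstructions up to isomorphism, then
$\Cert(q)$ is first-order definable.
\end{lemma}

\begin{proof}
A repair of $D$ restricts to a repair of any union of blocks of $D$. Hence $D$
is an obstruction if and only if some union of its blocks is a critical
obstruction. For a fixed database $C$, a first-order sentence can say that $D$
contains a copy of $C$ and has no other fact in the blocks that this copy meets.
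\end{proof}

\subsection{Circuits and locality}

Circuits have unbounded fan-in, and read a database on $N$ elements through the
adjacency matrices of its relations. We write $\AC$ for the non-uniform class of
problems with circuits of polynomial size and constant depth. A first-order
sentence of length $\ell$ translates effectively into circuits of depth
$O(\ell)$ and size $N^{O(\ell)}$. We shall use two standard results.

\begin{theorem}[H\aa stad \cite{Has}]\label{hastad}
There is a constant $\gamma>0$ such that, for all $d,n\ge2$, every circuit of
depth $d$ for the parity of $n$ bits has size at least $2^{\gamma n^{1/(d-1)}}$.
\end{theorem}

The \emph{$r$-neighbourhood} of an element of a relational structure is the
substructure induced by the elements at distance at most $r$ from it in the
Gaifman graph, with that element distinguished.

\begin{theorem}[Hanf locality, see {\cite[Chapter 4]{Lib}}]\label{hanf}
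For every first-order sentence there is an integer $r$ with the following
property. Two finite structures agree on the sentence whenever some bijection
between them preserves the isomorphism types of $r$-neighbourhoods.
\end{theorem}

\section{Constructions}

\subsection{Rule systems and links}

Let $\tau$ be a finite set of unary function symbols that includes $\prev$,
$\zero$ and $\one$. A \emph{$\tau$-structure} is a finite set on which these
symbols are interpreted as partial functions. An equation between terms holds
when both sides are defined and equal.

A \emph{rule} is a finite set of equations between $\tau$-terms in one variable
$y$, which includes
\[
\zero(y)=\zero(\prev(y))\quad\text{and}\quad \one(y)=\one(\prev(y)).
\]
An element $e$ is a \emph{$\rho$-step} if it satisfies the rule $\rho$ and
$\zero(e)\ne\one(e)$. A \emph{rule system} is a list
$\CS=(\rho_1,\dots,\rho_m)$ of $m\ge1$ rules that is deterministic in the
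following sense: in any $\tau$-structure, if a $\rho_i$-step and a $\rho_j$-step
have the same image under $\prev$, then $i=j$.

An \emph{$n$-link} is a sequence $y_0,\dots,y_n$ in a $\tau$-structure such
that, for $1\le i\le n$, the element $y_i$ is a step for some rule of $\CS$ and
$\prev(y_i)=y_{i-1}$. If $n\ge1$, the functions $\zero$ and $\one$ are constant
along the link and take different values. We call these values the \emph{bits}
of the link, and denote them by $0$ and $1$.

\subsection{The query of a rule system}

Add to $\tau$ new symbols $\fn{copy}_1,\dots,\fn{copy}_m$, and list all the
symbols as $f_1,\dots,f_p$. Consider the following equations in the variables
$x,z_1,\dots,z_m$:
\begin{equation}\label{E}
\fn{copy}_i(x)=x,\qquad \prev(z_i)=x,\qquad \rho_i(\fn{copy}_i(z_i))
\qquad(1\le i\le m).
\end{equation}
Here $\rho_i(t)$ stands for the equations of $\rho_i$ with $t$ in place of $y$.
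To keep the schema fixed, we take two further symbols $f,g$ and regard $f_j(t)$
as an abbreviation of $f(g^j(t))$.

The query $q_\CS$ uses five relations $F,F',G,G',V$. It has a variable $[t]$ for
each subterm $t$ of the terms in \eqref{E} and of the terms $\one(x)$ and
$\zero(z_i)$, after abbreviations are expanded. Its atoms are:
\begin{itemize}
\item[(i)] $F([t],[f(t)])$ and $F'([t],[f(t)])$, for each subterm $f(t)$;
\item[(ii)] $G([t],[g(t)])$ and $G'([t],[g(t)])$, for each subterm $g(t)$;
\item[(iii)] $V([x],[\one(x)])$, and $V([z_i],[\zero(z_i)])$ for $1\le i\le m$.
\end{itemize}
Finally, $[t]$ and $[t']$ are identified for each equation $t=t'$ in \eqref{E}.

Let $D$ be any database over these relations. Put $f(a)=b$ if both
$\{F(a,b)\}$ and $\{F'(a,b)\}$ are blocks of $D$, and define $g$ in the same way
from $G$ and $G'$. This interprets all of $f_1,\dots,f_p$ as partial functions
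on the elements of $D$. We write $a^0$ for the fact $V(a,\zero(a))$ and $a^1$
for the fact $V(a,\one(a))$, when these are defined.

A \emph{match} is a tuple $(x,z_1,\dots,z_m)$ of elements that satisfies
\eqref{E} and for which $x^1,z_1^0,\dots,z_m^0$ belong to $D$. These are the
\emph{facts of the match}. A \emph{selection} consists of one fact from each
block of the relation $V$.

\begin{lemma}\label{rigid}
$D$ is an obstruction for $q_\CS$ if and only if every selection contains all
the facts of some match.
\end{lemma}

\begin{proof}
The facts that define $f$ and $g$ form singleton blocks, so they belong to every
repair. A repair that contains the facts of a match therefore satisfies $q_\CS$.

Conversely, suppose that $a$ is the key of both an $F$-block and an $F'$-block,
and that $f(a)$ is undefined. Then one of the two blocks has at least two facts,
or they are singletons with different values. In either case we can choose facts
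from them with different values. Do this for every such $a$, and likewise for
$G$ and $G'$, and complete any given selection to a repair that respects these
choices. This repair contains both $F(a,b)$ and $F'(a,b)$ only if $f(a)=b$, and
similarly for $g$. So an assignment satisfying $q_\CS$ in it gives each variable
$[t]$ the value of the term $t$. This yields a match whose facts are in the
selection.
\end{proof}

\subsection{Dismantling}

A block of $V$ is \emph{dominated} if one of its facts belongs to no match. A
selection that tries to avoid all matches may as well choose that fact, so the
block can be discarded together with the matches that meet it. We call a match
\emph{live} if it meets no dominated block. An element is \emph{free} if it is
the key of an undominated block of $V$ with at least two facts.

The next lemma is where disjunction is obtained. The query tests each rule only
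on a copy of $z_i$, but a free element has to be its own copy.

\begin{lemma}\label{free}
If $a$ is free, then its block is $\{a^0,a^1\}$ and $\zero(a)\ne\one(a)$. If
$(x,z_1,\dots,z_m)$ is a match and $z_i$ is free, then $z_i$ is a
$\rho_i$-step. At most one index $i$ has this property.
\end{lemma}

\begin{proof}
The only facts with key $a$ that can belong to a match are $a^0$ and $a^1$. If
$a$ is free, then these facts are distinct, they form its block, and each
belongs to a match. Since $a^1\neq a^0$, the element $a$ is the first coordinate
of some match. Hence $\fn{copy}_i(a)=a$ for every $i$. So if $z_i$ is free, the
equations $\rho_i(\fn{copy}_i(z_i))$ say that $z_i$ satisfies $\rho_i$. The last
assertion follows from determinism, since $\prev(z_i)=x$ for every $i$.
\end{proof}

Live matches are thus of four kinds.
\begin{itemize}
\item If no coordinate is free, the match is \emph{unavoidable}.
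\item If some $z_i$ is free and $x$ is not, we say that $z_i$ is \emph{initial}.
\item If $x$ is free and no $z_i$ is, we say that $x$ is \emph{terminal}.
\item If $x$ and some $z_i$ are free, we say that $(x,z_i)$ is an \emph{arc}.
\end{itemize}
For fixed $\CS$, all these notions are first-order definable in $D$.

\begin{proposition}\label{paths}
$D$ is an obstruction for $q_\CS$ if and only if it has an unavoidable match, or
a directed path of arcs, possibly of length $0$, from an initial element to a
terminal element. Every directed path of $n$ arcs is an $n$-link.
\end{proposition}

\begin{proof}
By Lemma~\ref{rigid}, we must decide whether some selection avoids all matches.
We may assume that it chooses, in each dominated block, a fact belonging to no
match. Then only live matches matter, and the remaining choices assign $0$ or
$1$ to each free element. Such an assignment avoids all live matches exactly
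when there is no unavoidable match, initial elements receive $1$, terminal
elements receive $0$, and no arc leads from $1$ to $0$. The last three
conditions can be met if and only if no terminal element is reachable from an
initial one. The second assertion follows from Lemma~\ref{free}.
\end{proof}

\subsection{Realising links}\label{realise}

We now go from links to databases. Let $\BA$ be a $\tau$-structure, and let $Y$
be a union of pairwise disjoint links of positive length in $\BA$. Assume that
these links have the same bits $0,1$, that none of them repeats an element, and
that $\prev$ is undefined at the first element of each. Let $I$ and $T$ be
disjoint subsets of $Y$. The database $D(\BA,Y,I,T)$ is built as follows.
\begin{enumerate}
\item Put $\fn{copy}_i(y)=y$ for all $y\in Y$ and all $i$.
\item Suppose that $y\in Y$ is followed in its link by a $\rho_j$-step. For each
$i\ne j$, add two new elements $e$ and $e^*$. Put $\prev(e)=y$, $\zero(e)=0$ and
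$\fn{copy}_i(e)=e^*$, and let every symbol of $\tau$ fix $e^*$. We call $e$ the
\emph{$i$-th dummy} of $y$.
\item For each element $a$ at which some $f_j$ is now defined, add new elements
$a_1,\dots,a_p$. Put $g(a)=a_1$ and $g(a_j)=a_{j+1}$ for $j<p$, and put
$f(a_j)=f_j(a)$ whenever the right side is defined. Record the graph of $f$ in
both $F$ and $F'$, and that of $g$ in both $G$ and $G'$.
\item Add the facts $V(y,0)$ for $y\in Y\setminus I$, the facts $V(y,1)$ for
$y\in Y\setminus T$, and $V(e,0)$ for every dummy $e$.
\end{enumerate}

\begin{lemma}\label{real}
$D(\BA,Y,I,T)$ is an obstruction for $q_\CS$ if and only if, in one of the
links, an element of $I$ precedes an element of $T$.
\end{lemma}

\begin{proof}
On the elements present before (3), the term $f(g^j(\cdot))$ defines the
intended function $f_j$. Consider a match $(x,z_1,\dots,z_m)$. Its coordinates
are keys of $V$, and $\one$ is undefined on dummies, so $x\in Y$. Each $z_i$ is
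either the successor of $x$ in its link or the $i$-th dummy of $x$. Hence $x$
has a successor $y$. If $y$ is a $\rho_j$-step, then $x$ has no $j$-th dummy, so
$z_j=y$. The match thus contains $x^1$ and $y^0$.

Conversely, let $y$ be the successor of $x$, and suppose that $x^1$ and $y^0$
are in the database. Every equation between $\tau$-terms holds at each element
$e^*$. So $x$, $y$ and the dummies of $x$ form a match, and its facts other than
$x^1$ and $y^0$ lie in singleton blocks.

A selection therefore avoids all matches exactly when its values never pass from
$1$ to $0$ along a link. The only values imposed are $1$ on $I$ and $0$ on $T$,
and Lemma~\ref{rigid} completes the proof.
\end{proof}

\section{Bounded links}

Call a rule system \emph{anonymous} if, in its rules, $\prev$ is applied only to
the variable $y$, and neither $y$ nor $\prev(y)$ is a side of an equation. Such
a rule sees $y$ and $\prev(y)$ only through their images under the other
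functions. This allows us to duplicate the elements of a link.

\begin{lemma}\label{parity}
Let $\CS$ be anonymous. There is an integer $c$, computable from $\CS$, with the
following property. If $n\ge1$ and an $n$-link exists, then there are databases
$D_b$, for $b\in\{0,1\}^n$, on a common set of at most $cn$ elements, such that
\begin{itemize}
\item[(i)] the presence of any given fact depends on at most one bit of $b$;
\item[(ii)] $D_b$ is an obstruction for $q_\CS$ if and only if $b_1+\dots+b_n$
is odd.
\end{itemize}
\end{lemma}

\begin{proof}
Let $y_0,\dots,y_n$ be a link. Restrict the structure to the values taken at
$y_1,\dots,y_n$ by the subterms of the rules. This leaves $O(n)$ elements and
preserves the link.

Add new elements $(i,\varepsilon)$ for $0\le i\le n$ and
$\varepsilon\in\{0,1\}$. Every symbol other than $\prev$ acts on
$(i,\varepsilon)$ as it does on $y_i$. For $i\ge1$ put
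\[
\prev(i,\varepsilon)=(i-1,\varepsilon\oplus b_i).
\]
By anonymity, $(i,\varepsilon)$ is a step for the same rule as $y_i$. So the set
$Y$ of new elements is the union of two disjoint $n$-links, and the one that
starts at $(0,0)$ ends at $(n,b_1\oplus\dots\oplus b_n)$.

Let $D_b$ be the database of Section~\ref{realise} with $I=\{(0,0)\}$ and
$T=\{(n,1)\}$. Then (ii) follows from Lemma~\ref{real}. The dummies do not
depend on $b$. The only facts that do are those recording the value of $\prev$
at the elements $(i,\varepsilon)$, which gives (i).
\end{proof}

We obtain the following analogue of \cite[Theorem 2.5]{LLT}.

\begin{theorem}\label{equiv}
For an anonymous rule system $\CS$, the following conditions are equivalent:
\begin{enumerate}
\item $\Cert(q_\CS)$ is first-order definable;
\item $\Cert(q_\CS)$ is in $\AC$;
\item the links of $\CS$ have bounded length;
\item $q_\CS$ has finitely many critical obstructions up to isomorphism.
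\end{enumerate}
\end{theorem}

\begin{proof}
The implication (1) $\Rightarrow$ (2) is standard, and (4) $\Rightarrow$ (1) is
Lemma~\ref{finite}.

(2) $\Rightarrow$ (3). If links of every length exist, then Lemma~\ref{parity}
turns $\AC$ circuits for $\Cert(q_\CS)$ into $\AC$ circuits for parity. This
contradicts Theorem~\ref{hastad}.

(3) $\Rightarrow$ (4). Suppose that links have length at most $B$, and let $D$
be an obstruction. By Proposition~\ref{paths}, there is a set of at most $B+2$
live matches such that every selection contains the facts of one of them. Take
the blocks of $V$ that these matches meet; each has at most two facts. Add the
singleton blocks that define the values of $f$ and $g$ used by these matches.
The resulting union of blocks is an obstruction, and its size is bounded in
terms of $B$ and $\CS$. If $D$ is critical, it equals this union.
\end{proof}

\section{The undecidability of recognising first-order definable problems}

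\begin{theorem}\label{undec}
It is undecidable whether $\Cert(q)$ is first-order definable, for a given
Boolean conjunctive query $q$. This remains true for constant-free queries over
five binary relations whose first positions are their keys. It also remains true
with membership in $\AC$ in place of first-order definability.
\end{theorem}

We consider deterministic Turing machines with one two-way infinite tape and a
non-empty partial transition function $\delta$. A \emph{configuration} may have
any state and any tape contents, including infinitely many non-blank cells. A
machine is \emph{mortal} if it halts from every configuration.

\begin{theorem}[Hooper \cite{Hoo}]\label{hooper}
It is undecidable whether a given Turing machine is mortal.
\end{theorem}

Describe tapes relative to the head, so that the configurations form a compact
space. Those from which the machine runs for at least $n$ steps form a closed
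set, and these sets decrease with $n$. Hence a machine is mortal if and only if
its runs have bounded length.

Given a machine $M$, we define a rule system $\CS_M$. Encode the states by
distinct binary words of some length $k$, and do the same for the letters.
Besides $\prev$, $\zero$ and $\one$, we use the symbols $\fn{left}$,
$\fn{right}$, $\fn{next}$, $\fn{s}_1,\dots,\fn{s}_k$ and
$\fn{l}_1,\dots,\fn{l}_k$.

For a term $t$ and a state $s$, let $\mathrm{state}(t)=s$ abbreviate $k$
equations: the $j$-th is $\fn{s}_j(t)=\zero(y)$ or $\fn{s}_j(t)=\one(y)$,
according to the $j$-th bit of the code of $s$. Define $\mathrm{letter}(t)=a$ in
the same way from the symbols $\fn{l}_j$. Write $x$ for $\prev(y)$.

There is one rule for each transition $\delta(s,a)=(s',b,\mathit{dir})$. Besides
the two equations common to all rules, it contains
\[
\mathrm{state}(x)=s,\qquad \mathrm{letter}(\fn{right}(x))=a,\qquad
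\mathrm{state}(y)=s'.
\]
If the head moves right, it also contains
\begin{gather*}
\mathrm{letter}(\fn{left}(y))=b,\qquad
\fn{next}(\fn{left}(y))=\fn{left}(x),\\
\fn{right}(y)=\fn{next}(\fn{right}(x)).
\end{gather*}
If the head moves left, it also contains
\begin{gather*}
\fn{left}(y)=\fn{next}(\fn{left}(x)),\qquad
\fn{l}_j(\fn{right}(y))=\fn{l}_j(\fn{left}(x))\quad(1\le j\le k),\\
\mathrm{letter}(\fn{next}(\fn{right}(y)))=b,\qquad
\fn{next}(\fn{next}(\fn{right}(y)))=\fn{next}(\fn{right}(x)).
\end{gather*}
Two steps with the same predecessor have the same two distinct bits, so they
read the same pair $(s,a)$ from it. Thus $\CS_M$ is deterministic. It is
anonymous by inspection.

\begin{lemma}\label{runs}
For $n\ge1$, the system $\CS_M$ has an $n$-link if and only if $M$ has a run of
$n$ steps.
\end{lemma}

\begin{proof}
Let $y_0,\dots,y_n$ be a link in any structure. Associate to each element $e$ an
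infinite word $w(e)$ as follows. For $j\ge0$, its $j$-th letter is the one whose
code, written with the bits of the link, is given by the values of
$\fn{l}_1,\dots,\fn{l}_k$ at $\fn{next}^j(e)$. If these values are undefined or
do not form a code, the letter is blank.

Each $y_i$ now describes a configuration. Its state is given by the symbols
$\fn{s}_j$. The tape reads $w(\fn{right}(y_i))$ from the head rightwards, and
$w(\fn{left}(y_i))$ from the cell before the head leftwards. Let $y=y_i$ and
$x=y_{i-1}$, and write $w(\fn{right}(x))=au$. For a move to the right, the rule
gives
\[
w(\fn{left}(y))=b\,w(\fn{left}(x)),\qquad w(\fn{right}(y))=u.
\]
For a move to the left, it gives
\[
w(\fn{left}(x))=a'\,w(\fn{left}(y)),\qquad w(\fn{right}(y))=a'bu
\]
for some letter $a'$. So these configurations form a run.

Conversely, given a run of $n$ steps, restrict the tape to the cells within
distance $n+1$ of the initial head position. Take as elements $0$, $1$, one
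element $y_i$ for each configuration, and all words of length at most $2n+3$. On
a non-empty word, let $\fn{next}$ delete the first letter and let the $\fn{l}_j$
give the code of that letter. Let $\fn{left}(y_i)$ and $\fn{right}(y_i)$ be the
two parts of the restricted tape, read as above. Let the $\fn{s}_j$ give the
state, and put $\zero(y_i)=0$, $\one(y_i)=1$ and $\prev(y_i)=y_{i-1}$ for
$i\geq 1$, with the same bits at $y_0$. Then $y_0,\dots,y_n$ is a link.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{undec}]
The query $q_{\CS_M}$ is computable from $M$ and has the stated form. By
Lemma~\ref{runs}, the links of $\CS_M$ have bounded length if and only if $M$ is
mortal. So by Theorem~\ref{equiv}, the problem $\Cert(q_{\CS_M})$ is first-order
definable if $M$ is mortal, and lies outside $\AC$ otherwise. The result follows
from Theorem~\ref{hooper}.
\end{proof}

\begin{corollary}\label{nobound}
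There is no computable function $\beta$ such that every query $q$ with a
rewriting has one of length at most $\beta(q)$.
\end{corollary}

\begin{proof}
Suppose that $\beta$ exists. Given $M$, put $\ell=\beta(q_{\CS_M})$. If $M$ is
mortal and has a run of $n$ steps, then Lemmas~\ref{parity} and~\ref{runs} give
a circuit of depth $O(\ell)$ and size $(cn)^{O(\ell)}$ for the parity of $n$
bits. By Theorem~\ref{hastad}, we can compute an $n$ for which no such circuit
exists. Then $M$ is mortal if and only if it has no run of $n$ steps. This can
be tested on finitely many tape windows, which contradicts
Theorem~\ref{hooper}.
\end{proof}

\section{Between first-order definable and {\bf L}-hard problems}\label{secgap}

In an anonymous system, long links can be duplicated and crossed at will. We now
give a system in which each element of a link points to an earlier one, so that
long links can be inspected quickly in parallel.

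\begin{theorem}\label{gap}
There is a constant-free query $q$ over five binary relations such that
$\Cert(q)$ is not first-order definable, but has circuits of polynomial size and
depth $O(\log\log N)$. In particular, $\Cert(q)$ is not {\bf L}-hard under $\AC$
many-one reductions.
\end{theorem}

The system increments a binary counter, stored least significant digit first as
a stack of cells. A cell stands for a run of ones followed by a non-empty run of
zeros, and the two lengths are stored in unary. We use the symbols $\fn{top}$,
$\fn{tail}$, $\fn{mark}$, $\fn{run}$, $\fn{gap}$, $\fn{pred}$ and $\fn{flag}$,
together with $\prev$, $\zero$ and $\one$.

Write $c=\fn{top}(\prev(y))$, $d=\fn{tail}(c)$, $0=\zero(y)$ and $1=\one(y)$.
The system $\CS^*$ has four rules. Each consists of the two equations common to
all rules, one of (A0) and (A1), and one of (B0) and (B1). The first choice also
determines the term $c'$.
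\begin{itemize}
\item[(A0)] $\fn{flag}(\fn{run}(c))=0$. Here $c'=\fn{top}(y)$.
\item[(A1)] $\fn{flag}(\fn{run}(c))=1$,
$\fn{flag}(\fn{run}(\fn{top}(y)))=0$,
$\fn{gap}(\fn{top}(y))=\fn{pred}(\fn{run}(c))$,
$\fn{mark}(\fn{top}(y))=y$. Here $c'=\fn{tail}(\fn{top}(y))$.
\item[(B0)] $\fn{flag}(\fn{gap}(c))=0$,
$\fn{flag}(\fn{run}(c'))=1$,
$\fn{pred}(\fn{run}(c'))=\fn{run}(d)$,
$\fn{gap}(c')=\fn{gap}(d)$,
$\fn{mark}(c')=\fn{mark}(d)$,
$\fn{tail}(c')=\fn{tail}(d)$.
\item[(B1)] $\fn{flag}(\fn{gap}(c))=1$,
$\fn{flag}(\fn{run}(c'))=1$,
$\fn{flag}(\fn{pred}(\fn{run}(c')))=0$,
$\fn{gap}(c')=\fn{pred}(\fn{gap}(c))$,
$\fn{mark}(c')=\fn{mark}(c)$,
$\fn{tail}(c')=d$.
\end{itemize}
The flags of $\fn{run}(c)$ and $\fn{gap}(c)$ determine the rule, so $\CS^*$ is
deterministic. Let $\fn{jump}(y)$ denote $\fn{mark}(\fn{top}(\prev(y)))$. For a
$2$-adic integer $v$, let $\nu(v)$ be its $2$-adic valuation, with
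$\nu(0)=\infty$.

\begin{lemma}\label{jump}
For every link $y_0,\dots,y_n$ of $\CS^*$ with $n\ge1$, there is a $2$-adic
integer $v$ such that
\[
\fn{jump}(y_j)=y_{j-2^{\nu(v+j)}}\qquad\text{whenever } j\le n \text{ and }
2^{\nu(v+j)}<j.
\]
\end{lemma}

\begin{proof}
Make all functions total by adding a new element $\bot$ that they all fix. For
an element $e$, let $|e|\in\mathbb N\cup\{\infty\}$ be the number of consecutive
terms at the start of the sequence $e,\fn{pred}(e),\fn{pred}^2(e),\dots$ whose
flag is the bit $1$ of the link. Define an infinite word $w(e)$, whose symbols
are $1$ and marked zeros $0_a$, by
\[
w(e)=1^{|\fn{run}(e)|}\;\bigl(0_{\fn{mark}(e)}\bigr)^{|\fn{gap}(e)|+1}\;
w(\fn{tail}(e)).
\]
Anything that follows an infinite run is discarded. Each unfolding of this
definition contributes a symbol, so $w(e)$ is well defined.

Consider the step $y=y_j$, and put $\alpha=|\fn{run}(c)|$. If $\alpha$ is
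finite, then
\[
w(c)=1^\alpha\,0_{\fn{mark}(c)}\,u,\qquad\text{where }
u=\bigl(0_{\fn{mark}(c)}\bigr)^{|\fn{gap}(c)|}\,w(d).
\]
Both (B0) and (B1) give $w(c')=1u$. Both (A0) and (A1) then give
\begin{equation}\label{inc}
w(\fn{top}(y))=(0_y)^\alpha\,1\,u.
\end{equation}
If $\alpha=\infty$, then $w(c)=1^\infty$ and $w(\fn{top}(y))=(0_y)^\infty$.

Ignore the marks, and read $w(\fn{top}(y_0))$ as a $2$-adic integer $v$. It
follows that $w(\fn{top}(y_j))$ represents $v+j$, and that $\alpha=\nu(v+j)$ at
step $j$.

Now suppose that $j'=j-2^\alpha\ge1$, and number positions from $0$. Since
$\nu(v+j')>\alpha$, step $j'$ writes the symbol $0_{y_{j'}}$ in position
$\alpha$. The steps strictly between $j'$ and $j$ have valuation less than
$\alpha$, so by \eqref{inc} they do not change this position. Just before step
$j$, the symbol in position $\alpha$ is $0_{\fn{mark}(c)}$. Hence
$\fn{jump}(y_j)=\fn{mark}(c)=y_{j'}$.
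\end{proof}

\begin{lemma}\label{shallow}
$\Cert(q_{\CS^*})$ has circuits of polynomial size and depth $O(\log\log N)$.
\end{lemma}

\begin{proof}
Let $L$ be the least integer with $2^L>N$. For $1\le i\le n<N$ and
$0\le u<2^L$, we define a word $W_{n,u,i}$ in the letters $\fn{jump}$ and
$\prev$. Start at $j=n$, and repeat the following until $j=i$. If
$2^{\nu(u+j)}\le j-i$, record $\fn{jump}$ and subtract $2^{\nu(u+j)}$ from $j$.
Otherwise, record $\prev$ and subtract $1$ from $j$.

This word has length $O(L^2)$. Indeed, a jump starts at a valuation less than
$L$ and increases the valuation, so there are at most $L$ jumps in a row. If
$\prev$ is recorded at $j$, then $j-i<2^{\nu(u+j)}$. Every later index $j'$ then
has $\nu(u+j')=\nu(j-j')$, which is less than both $\nu(u+j)$ and $L$. So
$\prev$ is recorded at most $L+1$ times.

Let $y_0,\dots,y_n$ be a link with $1\le n<N$, let $v$ be given by
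Lemma~\ref{jump}, and let $u$ be its residue modulo $2^L$. Whether a valuation
is less than $L$, and its value if so, are unchanged when $v$ is replaced by
$u$. Hence applying the letters of $W_{n,u,i}$ in order takes $y_n$ to $y_i$.

The functions $\fn{jump}$ and $\prev$ are first-order definable in the database.
The partial function defined by each word $W_{n,u,i}$ is therefore computed, by
a balanced tree of compositions, in polynomial size and depth $O(\log L)$. There
are polynomially many words.

The circuit accepts if there is an unavoidable match, or an element that is both
initial and terminal. It also accepts if, for some $n$, some $u$ and some
terminal element $y$, the elements
\[
e_i=W_{n,u,i}(y)\quad(1\le i\le n),\qquad e_0=\prev(e_1)
\]
are defined and form a directed path of arcs, with $e_0$ initial. These tests
add constant depth. By Proposition~\ref{paths}, every accepted database is an
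obstruction. Conversely, a shortest path from an initial to a terminal element
is a link of length less than $N$, so it is found by one of the tests.
\end{proof}

\begin{lemma}\label{notfo}
$\Cert(q_{\CS^*})$ is not first-order definable.
\end{lemma}

\begin{proof}
Fix $s\ge1$. We build a link whose ends are far apart once its bits are removed.
To measure this, we give a \emph{height} to each element other than the bits.

Take elements $0$ and $1$, an element $\mathit{nil}$ of height $0$, and counters
$(h,j)$ of height $h$, for $1\le h\le 2s+1$ and $0\le j\le 2s+1$. Put
$\fn{flag}(h,0)=0$. For $j\ge1$, put $\fn{flag}(h,j)=1$ and
$\fn{pred}(h,j)=(h,j-1)$. The height of a cell will be one more than that of its
tail, and the height of $y_i$ will be that of $\fn{top}(y_i)$.

Let $\fn{top}(y_0)$ be a cell with run $(1,0)$, gap $(1,2s)$, mark $y_0$ and tail
$\mathit{nil}$. It represents $2s+1$ zeros. Apply the rules
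$n=\sum_{i<s}2^{2i+1}$ times, with bits $0$ and $1$. At each step, use new
elements for $y_i$ and for the one or two cells it creates. For the run of a new
cell of height $h$, use the counter of height $h$ with the required value. Since
$n<2^{2s}$, the last zero is never changed, so (B0) is never needed when
$d=\mathit{nil}$.

The following holds by induction on the steps: a cell of height $h$ has a run of
height $h$, a gap of height $h$ or $h-1$, and a mark of height $h$. Indeed,
suppose that $c$ has height $h$. In (B0) and (B1), the cell $c'$ has the height
of the cell whose mark it inherits, namely $h-1$ or $h$, and its gap has the
height of that cell's gap. In (A1), the new top has height $h$ or $h+1$, its gap
has height $h$, and its mark is $y$. Moreover, the heights of $y_{i-1}$ and $y_i$
differ by at most $1$. So every function whose value is not a bit changes the
height by at most $1$. The element $y_0$ has height $1$. The $2s+1$ digits of
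$n$ contain $s+1$ maximal runs of zeros, so $y_n$ has height at least $s+1$.

Let $\BA$ consist of two copies of this structure that share only $0$ and $1$.
Let $Y$ be the union of the two links $y_0,\dots,y_n$ and $y'_0,\dots,y'_n$, and
put
\[
D=D(\BA,Y,\{y_0\},\{y_n\}),\qquad D'=D(\BA,Y,\{y_0\},\{y'_n\}).
\]
By Lemma~\ref{real}, $D$ is an obstruction and $D'$ is not.

The elements $0$ and $1$ are never keys. Delete them from both databases,
replacing each fact $R(a,\varepsilon)$ with $\varepsilon\in\{0,1\}$ by a unary
fact $R_\varepsilon(a)$. A first-order sentence about the original databases
translates, independently of $s$, into one about the resulting structures. Give
each element added in Section~\ref{realise} the height of the element for which
it was added. Every remaining binary fact then joins elements whose heights
differ by at most $1$. So $y_0$ and $y_n$ are at distance at least $s$, and the
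two copies are not connected to each other.

Suppose that a rewriting exists. Let $r$ be given by Theorem~\ref{hanf} for its
translation, and take $s>2r$. The two structures differ only in the unary facts
at $y_n$ and $y'_n$. Consider the bijection that exchanges the two copies on the
elements within distance $r$ of $y_n$ or $y'_n$, and fixes all other elements.
The $r$-neighbourhood of a moved element contains neither $y_0$ nor $y'_0$. That
of a fixed element contains neither $y_n$ nor $y'_n$. So this bijection preserves
the types of $r$-neighbourhoods, and the rewriting takes the same value on $D$
and $D'$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gap}]
Take $q=q_{\CS^*}$ and apply Lemmas~\ref{shallow} and~\ref{notfo}. Parity is in
{\bf L}. An $\AC$ reduction from parity to $\Cert(q)$ would give it circuits of
polynomial size and depth $O(\log\log n)$, which Theorem~\ref{hastad} rules out.
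\end{proof}

\section{Conclusion}

Two features of the classification of self-join-free queries fail for
conjunctive queries in general. First-order definability of $\Cert(q)$ is
undecidable (Theorem~\ref{undec}), and its failure does not imply
{\bf L}-hardness (Theorem~\ref{gap}). Both failures occur over a fixed schema of
binary relations.

Theorem~\ref{equiv} gives a structural criterion only for the queries of
anonymous rule systems. We do not know whether every first-order definable
problem $\Cert(q)$ is solved by boundedly many rounds of one of the fixpoint
algorithms of \cite{FPSS}. Corollary~\ref{nobound} leaves room for such a
characterisation, provided that it is not effective.

Our queries use five relations, while the case of one binary relation is
classified in \cite{AKV}; the cases of two, three and four remain to be
determined. The queries also contain cycles, such as those formed by the
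parallel atoms of $F$ and $F'$. We leave open whether rewritability is decidable
for queries whose underlying multigraph is a tree with an arbitrary orientation.

\begin{thebibliography}{99}

\bibitem{AH} S.~Abiteboul and R.~Hull, Data functions, Datalog and negation,
\emph{Proc. SIGMOD}, 1988.

\bibitem{AKV} F.~Afrati, Ph.~Kolaitis and A.~Vasilakopoulos, Consistent answers
of conjunctive queries on graphs, arXiv:1503.00650.

\bibitem{ABC} M.~Arenas, L.~Bertossi and J.~Chomicki, Consistent query answers
in inconsistent databases, \emph{Proc. PODS}, 1999.

\bibitem{Ats} A.~Atserias, On digraph coloring problems and treewidth duality,
\emph{European J. Combin.} 29 (2008).

\bibitem{BER} J.~Bitner, G.~Ehrlich and E.~Reingold, Efficient generation of the
binary reflected Gray code and its applications, \emph{Comm. ACM} 19 (1976).

\bibitem{Fen} P.~Fenwick, A new data structure for cumulative frequency tables,
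\emph{Software: Practice and Experience} 24 (1994).

\bibitem{FPSS} D.~Figueira, A.~Padmanabha, L.~Segoufin and C.~Sirangelo, A simple
algorithm for consistent query answering under primary keys, \emph{Log. Methods
Comput. Sci.} 21(1:18) (2025).

\bibitem{FM} A.~Fuxman and R.~Miller, First-order query rewriting for
inconsistent databases, \emph{J. Comput. System Sci.} 73 (2007).

\bibitem{Has} J.~H\aa stad, Almost optimal lower bounds for small depth circuits,
\emph{Proc. STOC}, 1986.

\bibitem{HKMV} G.~Hillebrand, P.~Kanellakis, H.~Mairson and M.~Vardi, Undecidable
boundedness problems for Datalog programs, \emph{J. Logic Programming} 25 (1995).

\bibitem{Hoo} P.~Hooper, The undecidability of the Turing machine immortality
problem, \emph{J. Symbolic Logic} 31 (1966).

\bibitem{KOW1} P.~Koutris, X.~Ouyang and J.~Wijsen, Consistent query answering
for primary keys on path queries, \emph{Proc. PODS}, 2021; arXiv:2309.15270.

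\bibitem{KOW2} P.~Koutris, X.~Ouyang and J.~Wijsen, Consistent query answering
for primary keys on rooted tree queries, arXiv:2310.19642.

\bibitem{KW} P.~Koutris and J.~Wijsen, Consistent query answering for
self-join-free conjunctive queries under primary key constraints, \emph{ACM
Trans. Database Syst.} 42 (2017).

\bibitem{LLT} B.~Larose, C.~Loten and C.~Tardif, A characterisation of
first-order constraint satisfaction problems, \emph{Log. Methods Comput. Sci.}
3(4:6) (2007).

\bibitem{LT} B.~Larose and P.~Tesson, Universal algebra and hardness results for
constraint satisfaction problems, \emph{Theoret. Comput. Sci.} 410 (2009).

\bibitem{Lib} L.~Libkin, \emph{Elements of Finite Model Theory}, Springer, 2004.

\bibitem{W12} J.~Wijsen, Certain conjunctive query answering in first-order
logic, \emph{ACM Trans. Database Syst.} 37 (2012).

\bibitem{W19} J.~Wijsen, Foundations of query answering on inconsistent
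databases, \emph{SIGMOD Record} 48(3) (2019).

\end{thebibliography}

\end{document}
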